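\documentclass[12pt,reqno]{amsart}

\usepackage{amsfonts,amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{I\!\!I}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\title[No Decay Rate Guarantees Isometric Immersion]
{No Decay Rate of Negative Gauss Curvature Guarantees Isometric Immersion of a Complete Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Yau asked for a condition under which a complete surface of negative Gauss curvature can be realized isometrically in the three-dimensional Euclidean space, and suggested a rate of decay of the curvature. We show that no rate of decay is sufficient. For every positive continuous function $\eps$ there is a complete real analytic metric on the plane, with $-\eps(\rho)\le K<0$ at distance $\rho$ from the origin, for which no neighborhood of infinity has a $C^2$ isometric immersion in $\R^3$. In particular, finite total curvature is not sufficient, however small it is. The proof finds, in an arbitrary immersion, an infinite strip that is a graph, and applies an integral identity for the Monge--Amp\`ere equation on it. No bound on the second fundamental form is used.
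\end{abstract}

\maketitle

\section{Introduction}

An isometric immersion of a Riemannian manifold $(\M,\g)$ in $\R^m$ is a map $X$ with
\begin{equation}\label{iso}
dX\cdot dX=\g .
\end{equation}
Smooth solutions exist when $m$ is large, by the theorem of Nash \cite{Nash}. For surfaces in $\R^3$ the system \eqref{iso} is determined, and its type depends on the sign of the Gauss curvature $K$. For $K>0$ it is elliptic, and positively curved spheres were realized by Nirenberg \cite{Nir} and Pogorelov \cite{Pog}. Where $K$ vanishes, even local solvability may fail; see Pogorelov \cite{Pog2} and, for smooth metrics, the preprints \cite{NY,OA}. The book of Han and Hong \cite{HH} gives an account of the subject.

This paper concerns complete surfaces with $K<0$. Here the local problem is solvable, and by the work of Poznyak \cite{Poz} so is the problem on every geodesic disc of a complete simply connected surface. The obstructions are global. Hilbert \cite{Hil} excluded constant curvature. Efimov excluded surfaces with $\sup K<0$ \cite{Ef1}, and surfaces on which $K$ and $\nabla |K|^{-1/2}$ are bounded \cite{Ef2}; see \cite{GMT,Men} for results on ends. The hypotheses of Hilbert and Efimov force $|K|\ge c\rho^{-2}$ at large distance $\rho$ from a fixed point.

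In Problem 57 of \cite{Yau}, Yau asked for a sufficient condition for a complete negatively curved surface to be realized in $\R^3$, and suggested that a rate of decay of the curvature might be such a condition (see also \cite{HongICM}). The basic positive result is the following, in which $(\theta,\rho)$ are geodesic polar coordinates.

\begin{theorem*}[{\bf Hong \cite{Hong}, 1993}]
Let $(\M,\g)$ be smooth, complete and simply connected, with $K<0$. Suppose that, for some $\delta>0$, $\rho^{2+\delta}|K|$ decreases in $\rho$ outside a compact set, and that $\partial_\theta\ln|K|$, $\partial_\theta^2\ln|K|$ and $\rho\partial_\rho\partial_\theta\ln|K|$ are bounded. Then $(\M,\g)$ can be smoothly and isometrically immersed in $\R^3$.
\end{theorem*}

Cao, Huang and Wang \cite{CHW} treated slower rates, such as $|K|=\rho^{-2}(\ln\rho)^{-4}$. Cao, Han, Huang and Wang \cite{CHHW} then reached the condition $\int_\M|K|\,dA<\infty$, which had been suggested by Hong, and allowed some oscillation of $K$.

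In each of these theorems the decay condition comes with a monotonicity hypothesis and with bounds on derivatives of $\ln|K|$. They leave open whether some rate of decay is sufficient by itself, as in Yau's suggestion, and whether finite total curvature is. The answer to both questions is negative.

\begin{theorem}[{\bf Main Theorem}]\label{main}
Let $\eps:[0,\infty)\to(0,\infty)$ be any continuous function. There is a complete real analytic metric $\g$ on $\R^2$ whose Gauss curvature satisfies
\[
-\eps(\rho)\le K<0,
\]
where $\rho$ is the distance from the origin, and which has no $C^2$ isometric immersion in $\R^3$. In fact, the complement of a compact set never has such an immersion.
\end{theorem}

Like Efimov's first theorem, the obstruction depends on the size of the curvature and not on its derivatives. Theorem \ref{main} is a consequence of the following more precise statement.

\begin{theorem}\label{general}
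For $\eps$ as above there is a smooth function $k_*>0$ on $\R^2$, with $2k_*^2(z)\le\min\{\eps(|z|),e^{-4|z|}\}$, that has the following property. Let $(\M,\g)$ be a smooth complete simply connected surface with $K=-k^2<0$, identified with $\R^2$ by normal coordinates at a point $o$. Suppose that
\begin{itemize}
\item[(A1)] $C^{-1}k_*\le k\le Ck_*$ for some constant $C$;
\item[(A2)] $\int_\M|K|\,dA$ is not an integer multiple of $2\pi$.
\end{itemize}
Then no neighborhood of infinity in $\M$ has a $C^2$ isometric immersion in $\R^3$.
\end{theorem}

\begin{remark}
Taking $\eps$ small makes the total curvature in Theorem \ref{main} as small as we please. Thus the hypotheses on the variation of $K$ in \cite{Hong,CHW,CHHW} cannot be traded for any stronger hypothesis on its decay.
\end{remark}

\begin{remark}
Nothing is assumed about the immersion at infinity. It need not be proper or injective, and its second fundamental form may grow arbitrarily fast. Compare Chan and Treibergs \cite{CT}, where the end is embedded and the second fundamental form is square integrable.
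\end{remark}

\begin{remark}
The derivatives of $K$ are not small in our examples. We do not decide whether rapid decay of $K$ together with all its derivatives is sufficient, and we make no claim about $C^{1,1}$ immersions.
\end{remark}

The proof runs as follows. The function $k_*$ is extremely small, except on a sequence of thin annuli, called \emph{layers}, and on occasional \emph{rows} of tiny discs. Suppose that an immersion exists. Because of (A2), its differential cannot become parallel at infinity. From this we obtain an infinite strip on which the surface is a graph $f(x,y)$, and across which $p=f_x$ varies by a definite amount. On the strip we have
\begin{equation}\label{introid}
\frac{d^2}{dy^2}\int\varphi(p)\,dx=\int(f_{xy}^2-f_{xx}f_{yy})\,\varphi''(p)\,dx .
\end{equation}
For $\varphi\ge0$ the integral on the left is nonnegative, and it is nearly affine in $y$ where the surface is nearly flat. This has two consequences.
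\begin{itemize}
\item[(a)] The layers, acting at smaller and smaller scales, force $p$ to be essentially monotone in $x$, with controlled slope, on suitable intervals.
\item[(b)] A tiny disc of relatively large curvature cannot lie in such an interval.
\end{itemize}
The discs are spaced so closely that one of them does lie there.

Some ingredients have a history. The identity \eqref{introid} is a weak form of the classical partial Legendre transform, which takes $(p,y)$ as independent variables. In the fluid formulation of Chen, Slemrod and Wang \cite{CSW}, $p$ plays the role of the mass coordinate. The affine behavior in flat regions reflects the ruled structure of flat surfaces \cite{HN}, and the idea of playing this structure against inserted curvature appears in \cite{Pog2,NY}. Those local constructions require $K$ to vanish, and they have a bounded second fundamental form at their disposal. Here $K<0$ everywhere, and all control of the immersion must come from the metric.

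Section \ref{identity} proves the integral identity and defines $k_*$. Section \ref{strip} contains the core of the argument, a nonexistence theorem on a strip. Section \ref{geodesic} constructs the strip in geodesic coordinates and proves Theorems \ref{general} and \ref{main}.

\section{An Integral Identity and the Choice of the Curvature}\label{identity}

By a \emph{strip} we mean a set
\[
\Omega=\{(\xi(\alpha,y),y):\ 0\le\alpha\le1,\ y\ge y_0\},\qquad y_0\ge1,
\]
with $\xi\in C^1$ and $\xi_\alpha>0$. We call $y$ the \emph{time}, $\alpha$ the \emph{label}, and the curves $\alpha=\text{const}$ the \emph{lines}. For an interval $I$ of labels with ends $a<b$, the \emph{width} of $I$ at time $y$ is $|I|_y=\xi(b,y)-\xi(a,y)$. The part of $\Omega$ with labels in $I$ and times in $Y$ is written $I\times Y$. Double integrals on $\Omega$ are taken with respect to $dx\,dy$. For $f\in C^2(\Omega)$ put
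\[
p=f_x,\qquad \lambda=f_{xy}^2-f_{xx}f_{yy}.
\]

We use test functions $\Psi$ of the following kind, on a given interval of times. The interval $[0,1]$ is cut into finitely many pieces, and on the $i$-th piece $\Psi=\varphi_i(p,y)$ with $\varphi_i\in C^2$. Two consecutive functions $\varphi_i$ must agree near the values that $(p,y)$ takes on the line between them. The first and the last must be constant near the values taken on the lines $0$ and $1$, respectively. The symbols $\Psi_p,\Psi_y,\dots$ denote the partial derivatives of the $\varphi_i$.

\begin{lemma}\label{lemid}
For such a test function, $H(y)=\int(\Psi_pp_y-\Psi_y)\,dx$ satisfies
\[
H'(y)=\int(\lambda\Psi_{pp}-\Psi_{yy})\,dx .
\]
\end{lemma}

\begin{proof}
If $A$ and $q$ are $C^1$, then $\partial_y(A\partial_xq)-\partial_x(A\partial_yq)=\partial_yA\,\partial_xq-\partial_xA\,\partial_yq$ in the sense of distributions. With $A=\Psi_p$ and $q=f_y$ this gives
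\[
\partial_y(\Psi_pp_y-\Psi_y)-\partial_x(\Psi_pf_{yy})=\lambda\Psi_{pp}-\Psi_{yy}.
\]
Since $\Psi_p$ and $\Psi_y$ vanish near the two sides of $\Omega$, we may integrate in $x$.
\end{proof}

Suppose that the $\varphi_i$ depend only on $p$, and that $\Psi$ vanishes near the sides. Then
\begin{equation}\label{F}
F(y)=\int\Psi\,dx\qquad\text{satisfies}\qquad F''=\int\lambda\Psi_{pp}\,dx .
\end{equation}
Let $y_-<y_c<y_+$, and let
\[
\Gr(y)=\frac{(\min\{y,y_c\}-y_-)(y_+-\max\{y,y_c\})}{y_+-y_-}
\]
be the Green function of $[y_-,y_+]$ with pole $y_c$. Integrating \eqref{F}, we get
\begin{equation}\label{green}
F(y_c)+\int_{y_-}^{y_+}\!\!\int\Gr\lambda\Psi_{pp}\,dx\,dy
=\frac{y_+-y_c}{y_+-y_-}F(y_-)+\frac{y_c-y_-}{y_+-y_-}F(y_+).
\end{equation}

The lines may be very irregular, but some averaged curves are not. Suppose that $|p_1-p_0|=u>0$, and that $|p-p_0|\le u/10$ on the line $a$ and $|p-p_1|\le u/10$ on the line $b>a$. Choose $0\le\varphi\le1$, equal to $1$ within $u/4$ of $p_0$ and to $0$ within $u/4$ of $p_1$, with $|\varphi''|\le Cu^{-2}$. The \emph{center curve} of $[a,b]$ is
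\[
x=\gamma(y)=\xi(a,y)+\int_{\xi(a,y)}^{\xi(b,y)}\varphi(p)\,dx .
\]
It lies between the lines $a$ and $b$, and Lemma \ref{lemid} gives
\begin{equation}\label{center}
|\gamma''(y)|\le Cu^{-2}\int_{\xi(a,y)}^{\xi(b,y)}|\lambda|\,dx .
\end{equation}

The next lemma says that an interval on which $p$ varies little cannot lose most of its width. It requires no information on the widths of the neighboring intervals.

\begin{lemma}\label{lemtransport}
Let $A,\tau>0$. Suppose that $|p-p_0|\le r$ on an interval $I$ at time $y'$. Let $I^+\supset I$ be the component of the set of labels where $|p-p_0|<r+6A$ at that time, and assume that its closure lies in $(0,1)$. Assume also that, on $I^+\times[y',y'+2\tau]$, we have $0\le\lambda\le(A/\tau)^2$ and $p$ varies by at most $A$ along each line. Then at some time $y''\in[y'+\tau,y'+2\tau]$,
\[
|I^+|_{y''}\ge c_0|I|_{y'}\qquad\text{and}\qquad |p-p_0|\le r+7A\ \text{ on } I^+,
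\]
where $c_0>0$ is an absolute constant.
\end{lemma}

\begin{proof}
Only the first inequality needs proof. Choose a smooth convex function $R(p)$ that vanishes for $|p-p_0|\le r$ and satisfies $|R'|\le1$, $R''\le C/A$ and $R\ge|p-p_0|-r-A$. Let $\chi$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ near $2$. With $s=y-y'$, put
\[
\Psi=s\,\chi(s/\tau)\,Q_+^3\ \text{ on } I^+,\qquad Q=1+\frac s\tau-\frac{R(p)}A,
\]
and $\Psi=0$ elsewhere. This is a test function, because $Q\le0$ when $|p-p_0|\ge r+4A$.

We have $H(y')\le-|I|_{y'}$ and $H(y'+2\tau)=0$. For $s\le\tau$,
\[
\lambda\Psi_{pp}\le 6s\,Q_+\tau^{-2}\le\Psi_{yy},
\]
while $|\lambda\Psi_{pp}|+|\Psi_{yy}|\le C/\tau$ for $\tau\le s\le2\tau$. Hence Lemma \ref{lemid} gives
\[
|I|_{y'}\le \frac C\tau\int_{y'+\tau}^{y'+2\tau}|I^+|_y\,dy.\qedhere
\]
\end{proof}

These formulas suggest how to choose the curvature. Take a layer of thickness $h$ in which $\lambda\approx k^2$, with flat regions of length $d$ on both sides. By \eqref{green}, the layer restricts the distribution of $p$ at scales below $k\sqrt{hd}$. By Lemma \ref{lemtransport}, it blurs $p$ only at the much smaller scale $kh$. We therefore use a sequence of layers whose ranges of scales follow one another.

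We may assume that $\eps(\rho)\le e^{-4\rho}$. For positive integers $j$ put
\begin{equation}\label{param}
\begin{gathered}
\eta_j=\exp(-1.1^{\,j}),\qquad \Lambda_j=2^j,\qquad d_j=(10j)^{-2},\\
h_j=\Lambda_j^{-6}\eta_j^{0.2},\qquad k_j=\Lambda_j^4\eta_j^{0.9},\qquad \sigma_j=\Lambda_j^{-1}\eta_{j+1},\\
D_j=\eta_j^{0.1},\qquad s_j=\eta_j^{1.02},\qquad \ell_j=\eta_j^{1.21},\qquad\kappa_j=\eta_j^{0.3}.
\end{gathered}
\end{equation}
Then $\eta_{j+1}=\eta_j^{1.1}$, and $e^{Cj^4}=\eta_j^{-o(1)}$ for every $C$. Moreover,
\begin{equation}\label{rel}
k_j^2h_j=\Lambda_j^2\eta_j^2,\qquad k_jh_j=\sigma_j/\Lambda_j,\qquad \kappa_j^2\ell_j^2=\eta_j^2s_j .
\end{equation}
Choose integers $J_0<J_1<\cdots$ such that, for every $n\ge1$, we have $J_{n-1}\ge10^n$, $J_n-J_{n-1}\ge n$, and
\[
k_j^2\le\kappa_j^2\le\tfrac14\min_{[0,10^n]}\eps,\qquad 100(h_j+s_j)\le D_j\le d_j/100,\qquad 100\ell_j\le s_j
\]
for all $j>J_{n-1}$. Set
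\[
\rho_j=10^n-1/j\qquad\text{for } J_{n-1}<j\le J_n .
\]
Then $\rho_j\le j$, $\rho_j\to\infty$, and $\rho_{j+1}-\rho_j\ge50d_j$.

Write $\rho=|z|$ on $\R^2$. We define $k_*^2$ as the sum of the following smooth nonnegative functions.
\begin{itemize}
\item \emph{The background.} This is $\underline k^2$, where $\underline k>0$, $\underline k^2\le\eps/4$, and $\underline k\le e^{-1/\eta_j}e^{-\rho}$ on $\{\rho\ge\rho_{j-1}\}$ for every $j>J_0+1$.
\item \emph{The layers.} For each $j>J_0$, take a function that is at most $k_j^2$, is supported in $\{\rho_j\le\rho\le\rho_j+3h_j\}$, and equals $k_j^2$ on $\{\rho_j+h_j\le\rho\le\rho_j+2h_j\}$.
\item \emph{The rows.} For $j=J_1,J_2,\dots$ only, place equally spaced points on the circle $\rho=\rho_j+D_j$, with spacing between $s_j$ and $2s_j$. For each point take a function that is at most $\kappa_j^2$, is supported in the disc of radius $\ell_j$ about the point, and equals $\kappa_j^2$ on the concentric disc of radius $\ell_j/2$.
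\end{itemize}
The layers and the discs are disjoint and locally finite. So $k_*$ is smooth and positive, and $2k_*^2\le\eps$.

If $\g=d\rho^2+G^2d\theta^2$ satisfies (A1), then $k\le Ce^{-2\rho}$. The Jacobi equation $G_{\rho\rho}=k^2G$ and its consequence $(\rho G_\rho-G)_\rho=\rho k^2G$ give
\begin{equation}\label{polar}
\rho\le G\le C\rho,\qquad \rho G_\rho/G=1+O(1/\rho).
\end{equation}
In particular $\g$ is uniformly equivalent to the Euclidean metric of $\R^2$.

\section{Nonexistence on a Strip}\label{strip}

In this section $(\M,\g)$ satisfies (A1). Consider a strip $\Omega$, identified with a subset of $\M$ by a $C^1$ embedding, and a function $f\in C^2(\Omega)$, subject to the following conditions.
\begin{itemize}
\item[(H1)] On $\Omega$ the metric $\g$ is uniformly equivalent to $dx^2+dy^2$, and
\[
|x|\le y/20,\qquad y\le2\rho,\qquad |\rho_x|\le2,\qquad\rho_y\ge9/10 .
\]
\item[(H2)] $k^2\le\lambda\le Ck^2$, and $|dp/dy|\le Ck$ along every line.
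\end{itemize}
Since $k\le Ce^{-y}$, the function $p(\xi(\alpha,y),y)$ converges uniformly, as $y\to\infty$, to a continuous function $P(\alpha)$.

\begin{theorem}\label{thmstrip}
Conditions {\rm(H1)} and {\rm(H2)} cannot hold with $P(0)\neq P(1)$.
\end{theorem}

Suppose that they do. Below, $C$ and $c$ are positive constants that may depend on $\g$, $\Omega$ and $f$, but not on $j$. The index $j$ is always sufficiently large. By (H1),
\begin{equation}\label{trans}
\tfrac12\le\frac{d}{dy}\rho(\gamma(y),y)\le C\qquad\text{along any curve $x=\gamma(y)$ in $\Omega$ with }|\gamma'|\le\tfrac15 .
\end{equation}

The \emph{cell} $U(a,r)$ is the component containing $a$ of the set $\{\alpha:|P(\alpha)-P(a)|<r\}$. All the cells that we use have closure in $(0,1)$, so $|P-P(a)|=r$ at both of their ends. An interval $U$ is a \emph{$w$-tube after $y_1$} if $|U|_y\le wy$ for $y\ge y_1$, and $\overline U\times[y_1,\infty)$ contains a curve $x=\gamma(y)$, $y\ge y_1$, with $|\gamma'|\le1/10$. We call this curve its \emph{axis}.

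Let $Z_j=\{\rho_{j-1}+d_{j-1}<\rho\le\rho_j+d_j\}$ for $j>J_0+1$. By \eqref{rel}, $\int_{Z_j}k^2dA\le Cj\Lambda_j^2\eta_j^2$. Therefore
\[
m(E)=\iint_{E\times[y_0,\infty)}\Big(y^{-3}+\lambda\sum_j\Lambda_j^{-4}\eta_j^{-2}\mathbf 1_{Z_j}\Big)
\]
defines a finite measure on $[0,1]$. It has the property that
\begin{equation}\label{future}
\iint_{E\times[y_1,\infty)}\lambda\le\Lambda_j^4\eta_j^2\,m(E)\qquad\text{if }\rho>\rho_{j-1}+d_{j-1}\text{ on }E\times[y_1,\infty).
\end{equation}
We first show that cells of small measure are narrow.

\begin{lemma}\label{lemtube}
Let $r\ge\eta_j$ and $y_1\le2j$. Suppose that $\rho>\rho_{j-1}+d_{j-1}$ and $|p-P|\le r$ on $U(a,100r)\times[y_1,\infty)$. If $w=\Lambda_j^5\,m(U(a,100r))\le1$, then $U(a,50r)$ is a $w$-tube after $y_1$.
\end{lemma}

\begin{proof}
Write $m_0=m(U(a,100r))$. On $U(a,100r)$ let $\Psi$ be a function of $p$ with values in $[0,1]$, equal to $1$ for $|p-P(a)|\le60r$ and to $0$ for $|p-P(a)|\ge90r$, with $|\Psi_{pp}|\le Cr^{-2}$. Put $\Psi=0$ elsewhere. By \eqref{F} and \eqref{future},
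\[
\int_{y_1}^\infty y^{-3}F\,dy\le m_0,\qquad \int_{y_1}^\infty|F''|\,dy\le C\Lambda_j^4m_0 .
\]
By the first inequality, $0\le F\le Cy_1^2m_0$ at some point of $[y_1,2y_1]$ and at some point of $[3y_1,4y_1]$. The second then gives $|F'|\le C\Lambda_j^4m_0$ everywhere. Hence $|U(a,50r)|_y\le F(y)\le wy$.

Let $\gamma$ be the center curve of the interval from $a$ to the right end of $U(a,50r)$. By \eqref{center}, $\int_{y_1}^\infty|\gamma''|\le C\Lambda_j^4m_0\le1/20$. Since $|\gamma|\le y/20$, the limit of $\gamma'$ has modulus at most $1/20$. Thus $|\gamma'|\le1/10$.
\end{proof}

We now follow a nested sequence of cells through the layers. Say that \emph{stage $j$ is reached with constant $b_j>0$} if there are a label $a_j$ and a time $y_j$ such that the cells $U_j(t)=U(a_j,t\eta_j)$ have the following properties.
\begin{itemize}
\item[(a)] $U_j(100)$ has closure in $(0,1)$ and lies in an $\eta_j^{0.85}$-tube after $y_j$. At the point with label $a_j$ and time $y_j$ we have $\rho_j-3d_j\le\rho\le\rho_j-d_j$.
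\item[(b)] $m(U_j(100))\le600^j\eta_j$.
\item[(c)] $|U_j(1)|_{y_j}\ge b_j\eta_j$.
\end{itemize}
Note that $y_j\le2j$.

\begin{lemma}\label{lemstart}
For all large $n$, stage $j=J_{n-1}+1$ is reached with some constant $b_j>0$.
\end{lemma}

\begin{proof}
By (H1), $\max\rho\le2\min\rho$ on each section $y=\text{const}$ of $\Omega$. Let $y_1$ be the last time at which $\max\rho=8\cdot10^{n-1}$. Then $y_1\le2j$, and $\rho\ge4\cdot10^{n-1}>\rho_{j-1}+d_{j-1}$ for $y\ge y_1$.

Since $y\le2\rho$, a line spends time at most $Ci$ in $Z_i$. So for $y\ge y_1$, (H2) gives
\[
|p-P|\le C\sum_{i\ge j}ik_i+C\sum_{i\ge J_n}i\kappa_i+Ce^{-1/\eta_j}\le r:=\eta_j^{0.88}.
\]
Here we used $J_n-j\ge n-1$.

There are at least $c/r$ disjoint cells $U(a,100r)$ for which $P(a)$ lies in the middle third of the interval between $P(0)$ and $P(1)$. One of them has measure at most $Cr$. For this cell, $U(a,50r)$ is an $\eta_j^{0.85}$-tube after $y_1$, by Lemma \ref{lemtube}. In the same way, there are at least $cr/\eta_j$ disjoint cells $U(a',100\eta_j)$ with $a'\in U(a,r)$, and one of them has measure at most $C\eta_j\le600^j\eta_j$. Take its center as $a_j$. Let $y_j$ be the time at which the axis of the tube reaches $\rho=\rho_j-2d_j$. Then (a) and (b) hold, and (c) holds for some $b_j>0$.
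\end{proof}

\begin{lemma}\label{lemdrift}
If stage $j$ is reached, then $\rho>\rho_{j-1}+d_{j-1}$ and
\begin{equation}\label{drift}
|p-P|\le\sigma_j/10\qquad\text{on }U_j(100)\times[y_j,\infty).
\end{equation}
Moreover, $U_j(50)$ is a $w_j$-tube after $y_j$, where $w_j=\Lambda_j^5600^j\eta_j$.
\end{lemma}

\begin{proof}
Put $w=\eta_j^{0.85}$. On a section of the tube in (a), $\rho$ differs by at most $2wy$ from its value on the axis. By \eqref{trans}, it follows that $\rho\ge\rho_j-4d_j$ on the tube for $y\ge y_j$. It also follows that, for $i\ge j$, the tube meets the $i$-th layer during a time at most $C(h_i+iw)$, and the $i$-th row, if there is one, during a time at most $C(\ell_i+iw)$. Hence
\[
|p-P|\le C\sum_{i\ge j}\big(k_ih_i+\kappa_i\ell_i+i\kappa_iw\big)+Ce^{-1/\eta_j}\le C\sigma_j/\Lambda_j+Cj\eta_j^{1.15}.
\]
This proves \eqref{drift}. The last assertion follows from (b) and Lemma \ref{lemtube}.
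\end{proof}

When $j$ is fixed we omit it from $\eta,\sigma,h,d,D,s,\ell$ and $\kappa$. Let $Y=[y_j,y_j^+]$, where $y_j^+$ is the time at which the axis of $U_j(50)$ reaches $\rho=\rho_j+2d$. Lemma \ref{lemdrift} and \eqref{trans} describe the passage of this tube through $Z_j$.
\begin{itemize}
\item It meets the $j$-th layer only during an interval of \emph{layer times}, of length at most $Ch$. The distance from this interval to each end of $Y$ is comparable to $d$.
\item During a subinterval of \emph{core times}, of length at least $ch$, we have $\lambda\ge ck_j^2$ on its whole section.
\item If there is a $j$-th row, the tube meets it only during an interval of \emph{row times}, of length at most $\eta^{0.9}$. The distance from the layer times to the row times is comparable to $D$.
\item At all other times from $y_j$ until it meets the next layer, $k\le Ce^{-1/\eta}$ on the tube.
\end{itemize}
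All the test functions below satisfy the matching conditions because of \eqref{drift}.

The next lemma is the step from the scale $\eta$ to the scale $\sigma$.

\begin{lemma}\label{lemlayer}
Suppose that stage $j$ is reached with constant $b_j$. Then there are a label $a\in U_j(4)$ and a core time $y_c$ such that
\begin{equation}\label{heavy}
m(U(a,100\eta_{j+1}))\le600^{j+1}\eta_{j+1},\qquad \nu(U(a,3\sigma))\ge c\,b_j\eta^2\sigma .
\end{equation}
Here $\nu(E)=\iint_{E\times Y}\Gr\lambda$, and $\Gr$ is the Green function of $Y$ with pole $y_c$.
\end{lemma}

\begin{proof}
Let $r$ run through $[2\eta,3\eta]$ in steps of $300\eta_{j+1}$, and let $a^-(r)<a^+(r)$ be the ends of $U(a_j,r)$. For each sign, the cells $U(a^\pm(r),100\eta_{j+1})$ are pairwise disjoint and lie in $U_j(4)$. By (b), we can fix $r$ so that both ends satisfy the first inequality of \eqref{heavy}. Put $I=U(a_j,r)$ and $E^\pm=U(a^\pm,3\sigma)$. Let $y_c$ minimize $|I|_y$ over the core times.

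With $v=p-P(a_j)$, define
\[
\Psi=\begin{cases}(r+\sigma)^2-v^2&\text{on }I\setminus(E^-\cup E^+),\\[2pt]
\big((r+\sigma)^2-v^2\big)\,\chi\big((r-|v|)/\sigma\big)&\text{on }I\cap E^\pm,\end{cases}
\]
and $\Psi=0$ outside $I$. Here $0\le\chi\le1$ is smooth, vanishes on $(-\infty,1]$, and equals $1$ on $[2,\infty)$. The pieces match, because $|P-P(a_j)|=r-3\sigma$ at the inner end of $E^\pm$.

We have $0\le\Psi\le16\eta^2$, and $\Psi\ge\eta^2$ on $U_j(1)$. On $E^\pm$ we have $|\Psi_{pp}|\le C\eta/\sigma$, and on the rest of $I$ we have $\Psi_{pp}=-2$. So \eqref{green} and (c) give
\[
c\,b_j\eta^3\le16\eta^2|I|_{y_c}-2\nu(I)+C\frac\eta\sigma\big(\nu(E^-)+\nu(E^+)\big).
\]
By the choice of $y_c$ and by \eqref{rel},
\[
\nu(I)\ge c\,d\,k_j^2h\,|I|_{y_c}=c\,d\Lambda_j^2\eta^2|I|_{y_c}\ge8\eta^2|I|_{y_c}.
\]
Hence one of the labels $a^\pm$ satisfies the second inequality of \eqref{heavy}.
\end{proof}

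\begin{lemma}\label{lemstep}
Suppose that stage $j$ is reached with constant $b_j$. Then stage $j+1$ is reached with constant $\eta_j^Cb_j$. If there is no $j$-th row, it is reached with constant $e^{-Cj^3}b_j$.
\end{lemma}

\begin{proof}
Take $a_{j+1}=a$ from Lemma \ref{lemlayer}. Then (b) holds at stage $j+1$. So does the first part of (a), since $U_{j+1}(100)\subset U_j(50)$ and $w_j\le\eta_{j+1}^{0.85}$.

Let $E=U(a,3\sigma)$. By \eqref{heavy}, $|E|_y\ge c\,b_j\eta^2\sigma$ at some time $y\in Y$. If there is no row, \eqref{heavy} and \eqref{rel} give more:
\begin{equation}\label{alt}
\begin{split}
&\text{either }\ |E|_y\ge c\Lambda_j^{-2}b_j\sigma\ \text{ at a layer time,}\\
&\text{or }\ |E|_y\ge e^{1/\eta}b_j\ \text{ at some time in }Y.
\end{split}
\end{equation}
Starting from the time in question, we apply Lemma \ref{lemtransport} repeatedly with $p_0=P(a)$. Initially $I=E$ and $r=4\sigma$. In each step we take $A=C\tau\sup k$, the supremum being taken over the tube $U_j(50)$ during the step.

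To choose $\tau$, consider the first interval of layer times or row times of index $j$ that has not yet been passed. Let $u$ be the bound for its length given above. If the current time is within $u$ of that interval, take $\tau=2u$; this step passes the interval. Otherwise let $\tau$ be the smaller of $cd$ and half the distance to the interval. When no such interval remains, take $\tau=cd$. We stop as soon as $\rho\ge\rho_{j+1}-3d_{j+1}$ on the line $a$, and call this time $y_{j+1}$. If $c$ is small, the second part of (a) holds there, and no step has met the next layer.

The sum of the numbers $A$ is at most
\[
C\big(k_jh+\kappa\eta^{0.9}+je^{-1/\eta}\big)=o(\sigma).
\]
Thus $|p-P(a)|\le5\sigma$ on all the successive intervals. By \eqref{drift} they stay in $U(a,6\sigma)\subset U_{j+1}(1)$, which justifies each application of Lemma \ref{lemtransport}.

The number of steps is at most $Cj^3+C\ln(1/\eta)$, so the width is multiplied by at least $\eta^C$. If there is no row and we start at a layer time, the number of steps is at most $Cj^3$, and the width is multiplied by at least $e^{-Cj^3}$. Together with \eqref{alt}, this gives (c) with the stated constants.
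\end{proof}

\begin{proof}[Proof of Theorem \ref{thmstrip}]
By Lemmas \ref{lemstart} and \ref{lemstep}, all large stages are reached. For $j=J_n$ the constants satisfy
\[
\ln(1/b_j)\le C+Cj^4+C\sum_{n'<n}1.1^{J_{n'}}=o\big(\ln(1/\eta_j)\big),
\]
because $J_n-J_{n-1}\to\infty$. We derive a contradiction at stage $j=J_n$ for large $n$. The notation $A\lesssim B$ means that $A\le\eta^{-o(1)}B$ as $n\to\infty$, uniformly in all other parameters.

Take $a$, $y_c$, $\Gr$ and $\nu$ from Lemma \ref{lemlayer}. By Lemma \ref{lemdrift}, \eqref{future} and \eqref{heavy},
\begin{equation}\label{known}
|U_j(50)|_y\lesssim\eta\ \text{ on }Y,\qquad \nu(U_j(50))\lesssim\eta^3,\qquad\nu(U(a,3\sigma))\gtrsim\eta^2\sigma .
\end{equation}
Since $\Gr\ge cd$ at the layer and row times, we also have $\iint_{E\times Y}\lambda\lesssim\nu(E)+e^{-1/\eta}$ for $E\subset U_j(50)$. By \eqref{green}, every test function supported in $U_j(50)$ and built from functions of $p$ satisfies
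\begin{equation}\label{twosided}
\Big|\iint\Gr\lambda\Psi_{pp}\Big|\lesssim\eta\sup|\Psi| .
\end{equation}

\medskip
{\bf Step 1.} \emph{An upper bound for $\nu$.} We claim that
\begin{equation}\label{upper}
\nu(U(\alpha,u))\lesssim\eta^2u\qquad\text{for }\alpha\in U_j(10),\quad\sigma\le u\le\eta/10 .
\end{equation}
Choose $\psi$ supported in $[-\eta/2,\eta/2]$, with $0\le\psi\le\eta$ and $\psi''\le C/\eta$ everywhere, and with $\psi''\le-c/u$ on $[-2u,2u]$. Apply \eqref{twosided} to $\Psi=\psi(p-P(\alpha))$ on $U(\alpha,\eta)$, extended by zero. We obtain $u^{-1}\nu(U(\alpha,u))\lesssim\eta^2+\eta^{-1}\eta^3$, which is \eqref{upper}.

\medskip
{\bf Step 2.} \emph{An interval on which $P$ is almost monotone.} Let $\Psi$ be a test function built from functions of $p$, which vanishes to the left of $U_j(5)$, is constant to the right of it, and satisfies $|\Psi|\le C\eta^{1.01}$. Then
\begin{equation}\label{lip}
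\Big|\iint\Gr\lambda\Psi_{pp}\Big|\lesssim\eta^{2.01}.
\end{equation}
Indeed, the constant can be cut off between the right ends of $U_j(10)$ and $U_j(20)$, by a function of $p$ whose second derivative is at most $C\eta^{-0.99}$ in modulus. Then \eqref{known} and \eqref{twosided} apply.

Let $\Phi$ be a smooth convex function with $\Phi(v)=v_+$ for $|v|\ge5\sigma$, with $\Phi''\le C/\sigma$ everywhere, and with $\Phi''\ge c/\sigma$ for $|v|\le4\sigma$. Write $U(a,10\sigma)=(a',a'')$, and let $a'''$ be the right end of $U(a,\eta^{1.01})$. Replacing $f$ by $-f$ if necessary and subtracting a multiple of $x$, we may assume that $P(a)=0$ and $P(a')=-10\sigma$.

We use three test functions. Each is $0$ to the left of $a'$ and equals $\Phi(p)$ on $[a',a'']$. By \eqref{known}, this piece contributes
\begin{equation}\label{theta}
\iint_{[a',a'']\times Y}\Gr\lambda\Phi''(p)\gtrsim\eta^2
\end{equation}
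to the integral in \eqref{lip}.

First suppose that $P(a'')=-10\sigma$. Then we may continue $\Psi$ by zero, and \eqref{theta} contradicts \eqref{lip}. So $P(a'')=10\sigma$.

Next suppose that $P(\beta)=P(\alpha)-20\sigma$ for some $a''\le\alpha<\beta\le a'''$. Put $p_1=P(\alpha)-10\sigma$. Continue $\Psi$ by $p$ on $[a'',\alpha]$, by $p_1+\Phi(p-p_1)$ on $[\alpha,\beta]$, and by the constant $p_1$ afterwards. Now $\Psi_{pp}\ge0$ everywhere, and again \eqref{theta} contradicts \eqref{lip}. Therefore
\begin{equation}\label{mono}
P(\beta)>P(\alpha)-20\sigma\qquad\text{whenever }a''\le\alpha<\beta\le a''' .
\end{equation}
In particular $P(a''')=\eta^{1.01}$.

Let $M=\lfloor\eta^{1.01}/(600\sigma)\rfloor$. For $1\le i\le5M+1$, let $z_i$ be the first label after $a''$ at which $P=100i\sigma$. For $i\le5M$ put $I_i=[z_i,z_{i+1}]$. By \eqref{mono},
\begin{equation}\label{range}
P(z_i)-20\sigma<P\le P(z_{i+1})\qquad\text{on }I_i .
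\end{equation}
For the third test function, put $p_1=P(z_i)+50\sigma$. Continue $\Psi$ by $p$ on $[a'',z_i]$, by $p-\Phi(p-p_1)$ on $I_i$, and by $p_1$ afterwards. By \eqref{lip}, the contribution of $I_i$ must nearly cancel \eqref{theta}. Hence
\begin{equation}\label{lower}
\nu(I_i)\gtrsim\eta^2\sigma,\qquad1\le i\le5M .
\end{equation}

\medskip
{\bf Step 3.} \emph{Widths near the row.} Call $u=100\sigma(i'-i)$ the \emph{amplitude} of $[z_i,z_{i'}]$. By \eqref{center}, \eqref{upper} and \eqref{range}, the center curve $\gamma$ of this interval satisfies $\int_Y|\gamma''|\lesssim\eta^2/u$. It stays within distance $\lesssim\eta$ of the axis of $U_j(50)$ during $Y$, and $|Y|\gtrsim1$. So for any two such curves $\gamma,\tilde\gamma$ with amplitudes at least $u$,
\begin{equation}\label{slopes}
|\gamma'|\le\tfrac15,\qquad|\gamma'-\tilde\gamma'|\lesssim\eta^2/u\qquad\text{on }Y .
\end{equation}

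We first show that the intervals $I_i$ are narrow:
\begin{equation}\label{fine}
|I_i|_y\lesssim\eta^{1.05}\qquad\text{for }M/2\le i\le9M/2,\quad|y-y_c|\le CD .
\end{equation}
Adjoin to $I_i$, on each side, an interval of the above kind with amplitude comparable to $\eta^{1.05}$. By \eqref{upper} the union has $\nu$-measure $\lesssim\eta^{3.05}$. By \eqref{rel} it therefore has width $\lesssim\eta^{1.05}$ at some core time. The center curves of the two adjoined intervals enclose $I_i$. By \eqref{slopes}, their distance changes by $\lesssim\eta^{0.95}D=\eta^{1.05}$ in time $CD$. This proves \eqref{fine}.

Next we show that the $I_i$ together are wide enough to contain a disc. Group them into five consecutive intervals $V_1,\dots,V_5$, each made of $M$ of them. Let $\gamma_-$ and $\gamma_+$ be the center curves of $V_2$ and $V_4$, and let $w=\gamma_+(y_c)-\gamma_-(y_c)$. By \eqref{slopes},
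\[
\gamma_+(y)-\gamma_-(y)=w+O(\eta^{1.08})\qquad\text{for }|y-y_c|\le CD .
\]
Let $z$ be the point at which the curve $(\gamma_-+\gamma_+)/2$ crosses the circle $\rho=\rho_j+D$. By \eqref{trans}, each disc of the row that meets $V_3\times Y$ is within distance $C(w+s)$ of $z$. So there are at most $C(w+s)/s$ such discs. Adding the contributions of the layer, the discs and the background, we get from \eqref{lower} and \eqref{rel} that
\[
\eta^{3.01}\lesssim\nu(V_3)\lesssim k_j^2h\,(w+s)+\kappa^2\ell^2\,\frac{w+s}s\lesssim\eta^2(w+s).
\]
Since $s=\eta^{1.02}$, we conclude that $w\gtrsim\eta^{1.01}$, and so $w/s\to\infty$.

The region between $\gamma_-$ and $\gamma_+$ contains the coordinate ball of radius $cw$ about $z$. By (H1) it contains a metric ball of $\M$ of comparable radius. Hence it contains an entire disc $\Delta$ of the row, at distance at least $cw$ from both curves.

\medskip
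{\bf Step 4.} \emph{The contradiction.} Let $(x_*,y_*)$ be the center of $\Delta$, and let $\gamma_i$ be the center curve of $I_i$. Fix a large constant $C_1$. Let $i$ be the largest index with $\gamma_i(y_*)\le x_*-C_1\ell$, and let $i'$ be the smallest index with $\gamma_{i'}(y_*)\ge x_*+C_1\ell$. Then $M\le i<i'\le4M+1$. Since the slopes are at most $1/5$, the disc $\Delta$ lies strictly between $\gamma_i$ and $\gamma_{i'}$.

Let $Y_*=[y_*-cD,y_*+cD]$, with $c$ so small that $Y_*$ contains no layer time. We claim that $I_{i-1}\times Y_*$ meets no disc. This region lies between $\gamma_{i-2}$ and $\gamma_i$, so it misses $\Delta$. By \eqref{fine} and the choice of $i$, both of these curves pass within distance $\lesssim\eta^{1.05}$ of $x_*$ at time $y_*$. Apply \eqref{trans} to their convex combinations. It shows that each point of the region with $|\rho-\rho_j-D|\le\ell$ is within distance $\lesssim\eta^{1.05}$ of $\Delta$. The other discs are at distance at least $c\eta^{1.02}$ from $\Delta$, so the claim follows. In the same way, $I_{i'+1}\times Y_*$ meets no disc.

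Now take
\[
\Psi=\big(p-P(z_{i-1})\big)\big(P(z_{i'+2})-p\big)\qquad\text{on }I_i\cup\dots\cup I_{i'} .
\]
On $I_{i-1}$, multiply this expression by a cutoff function of $p$ that rises from $0$ to $1$ between $P(z_{i-1})+10\sigma$ and $P(z_i)-10\sigma$. Do the symmetric thing on $I_{i'+1}$, and put $\Psi=0$ elsewhere. By \eqref{range}, $\Psi\ge0$. We have $\Psi_{pp}=-2$ on $I_i\cup\dots\cup I_{i'}$. On the two cutoff intervals, $|\Psi_{pp}|\le\eta^{-1}$, and $\lambda\le Ce^{-2/\eta}$ during $Y_*$. So \eqref{green}, applied on $Y_*$ with pole $y_*$, gives
\begin{equation}\label{big}
F(y_*)\ge cD\iint_\Delta\lambda-e^{-1/\eta}\ge cD\kappa^2\ell^2=c\,\eta^{3.12}.
\end{equation}

We now bound $F(y_*)$ from above. The part of the section with $|x-x_*|<C_1\ell$ contributes at most $C\eta^2\ell$. By the choice of $i$ and $i'$, the rest of the support of $\Psi$ lies in $I_{i-1}\cup I_i\cup I_{i+1}$ and $I_{i'-1}\cup I_{i'}\cup I_{i'+1}$. There $\Psi\le C\eta\sigma$, by \eqref{range}. Hence \eqref{fine} gives
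\[
F(y_*)\lesssim\eta^2\ell+\eta\sigma\,\eta^{1.05}\le\eta^{3.21}+\eta^{3.15}.
\]
For large $n$ this contradicts \eqref{big}.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{general} in Geodesic Coordinates}\label{geodesic}

Let $(\M,\g)$ satisfy (A1) and (A2), and suppose that $X$ is a $C^2$ isometric immersion of a neighborhood of infinity. We shall construct a strip that contradicts Theorem \ref{thmstrip}. The construction uses only (A2) and the bounds $0<k\le Ce^{-2\rho}$.

Orient $\M$. A geodesic ray $\Gamma$ from $o$, extended to a complete geodesic, determines global geodesic coordinates. Here $t$ is the arc length along the geodesic, $x$ is the signed distance from it, and
\[
\g=dx^2+B^2dt^2,\qquad B_{xx}=k^2B,\qquad B(0,t)=1,\quad B_x(0,t)=0 .
\]
We choose the sign of $x$ so that the frame $e_1=\partial_x$, $e_2=B^{-1}\partial_t$ is positive. Its connection form is $B_x\,dt$. We have $\max\{|x|,|t|\}\le\rho\le|x|+|t|$, and so $k\le Ce^{-|x|-|t|}$. Gronwall's inequality then gives, for $t\ge0$,
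\begin{equation}\label{B}
|B_x|\le Ce^{-2t},\qquad1\le B\le1+Ce^{-2t}|x|,\qquad kB\le Ce^{-t}.
\end{equation}

Let $\Gamma'$ be obtained by turning $\Gamma$ about $o$ through an angle $\vartheta_0>0$. We mark the objects belonging to $\Gamma'$ by primes. Let $\vartheta$ be the oriented angle from $e_2$ to $e_2'$, and put
\[
\bar\vartheta=\vartheta_0+\int_S|K|\,dA,
\]
where $S$ is the sector between the rays. By \eqref{polar}, $\bar\vartheta\le C\vartheta_0$.

\begin{lemma}\label{lemangle}
If $\bar\vartheta<\pi/4$, then $\vartheta\to\bar\vartheta$ and $t,t'\to\infty$ along each of the two rays. If $L>0$ and $\bar\vartheta\le1/(10L+10)$, then $\vartheta\to\bar\vartheta$ uniformly in the cone $|x|\le Lt$ as $t\to\infty$. For large $t$ we have, in this cone,
\[
t/2\le t'\le(L+1)t,\qquad|x'|\le2(L+1)t' .
\]
\end{lemma}

\begin{proof}
Consider the triangle formed by $o$, a point of $\Gamma$, and its foot on $\Gamma'$. By the Gauss--Bonnet formula, $\vartheta-\vartheta_0$ at that point equals the integral of $|K|$ over the triangle. So $\vartheta_0\le\vartheta\le\bar\vartheta$ on $\Gamma$. It follows that $|x'|\le t\sin\bar\vartheta$ and $t'\ge(1-\sin\bar\vartheta)t$ on $\Gamma$. The triangles therefore exhaust $S$, and $\vartheta\to\bar\vartheta$. The same argument applies on $\Gamma'$.

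For the second part, move from $\Gamma$ along a geodesic $t=\text{const}$. The frame $(e_1,e_2)$ is parallel along it. As long as $t'\ge t/2$, \eqref{B} gives $|\partial_x\vartheta|\le Ce^{-t}$. For large $t$ and $|x|\le Lt$ we then have $|\partial_xt'|\le|\sin\vartheta|\le2\bar\vartheta$, and so $t'\ge0.9t-0.2t$. Hence $t'\ge t/2$ persists up to $|x|=Lt$. The remaining inequalities follow from $\rho\le(L+1)t$.
\end{proof}

For large $t$ put $T=dX(e_1)$, $E=dX(e_2)$ and $N=T\times E$. These fields are $C^1$, and
\[
dT=B_x\,dt\,E+\II(e_1,\cdot)\,N .
\]
The Gauss equation $\det\II=-k^2$ holds for $C^2$ immersions. It follows by differentiating $E\cdot dT=B_x\,dt$ in the sense of distributions.

At each point there is a number $v$ with $|\II(e_1,\partial_t+v\partial_x)|<2kB$. This is clear if $\II(e_1,e_1)\ne0$. Otherwise $|\II(e_1,e_2)|=k$, and any $v$ will do. The condition is open, and it is convex in $v$. So a partition of unity gives a smooth vector field
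\begin{equation}\label{V}
V=\partial_t+v\partial_x\qquad\text{with}\qquad|VT|\le Ce^{-t}.
\end{equation}
We fix such a field for each ray, and call its integral curves $V$-\emph{lines}. They may escape to $x=\pm\infty$ in finite time.

A \emph{band} is the closed region between two $V$-lines that exist for all $t\ge t_0$ and stay in a cone $|x|\le Lt$. We label its $V$-lines by $\alpha$, and we increase $t_0$ whenever convenient. By \eqref{V}, $T$ converges uniformly on a band to a continuous function $T_\infty(\alpha)$. The band is \emph{nontrivial} if $T_\infty$ is not constant.

\begin{lemma}\label{lemosc}
There is a ray $\Gamma$ such that $\sup_x|T(x,t)-T(0,t)|>e^{-t/2}$ for arbitrarily large values of $t$.
\end{lemma}

\begin{proof}
Suppose not. Then for every ray, all large $t$ and all $R>0$,
\[
\Big|T(0,t)-\frac{X(R,t)-X(0,t)}R\Big|\le e^{-t/2}.
\]
By \eqref{B}, the $t$-derivative of the quotient has length at most $2/R+Ce^{-2t}$. Letting $R\to\infty$, we see that $T(0,t)$ converges as $t\to\infty$. Hence $T(x,t)$ converges to a constant vector, uniformly in $x$.

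Choose rays $\Gamma_1,\dots,\Gamma_q$ in cyclic order so that each consecutive pair $\Gamma_i,\Gamma_{i+1}$ has $\bar\vartheta_i<\pi/4$. Let $T_i$ be the limit vector for $\Gamma_i$. By Lemma \ref{lemangle}, $T_i\cdot T_{i+1}=\cos\bar\vartheta_i$, and $N$ tends to $T_i\times T_{i+1}/\sin\bar\vartheta_i$ along both $\Gamma_i$ and $\Gamma_{i+1}$. So $N$ has the same limit along all the rays, and $T_{i+1}$ is obtained from $T_i$ by the rotation through $\bar\vartheta_i$ about this limit. It follows that
\[
2\pi+\int_\M|K|\,dA=\sum_i\bar\vartheta_i\in2\pi\mathbb Z,
\]
contrary to (A2).
\end{proof}

\begin{lemma}\label{lemband}
For this ray there is a nontrivial band.
\end{lemma}

\begin{proof}
Take a large time $t_0$ as in Lemma \ref{lemosc}. By \eqref{B} and \eqref{V}, there is a number $\epsilon=Ce^{-t_0}$ such that $T$ varies by at most $\epsilon$ along any $V$-line after $t_0$, and
\begin{equation}\label{Bint}
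\int_{t_0}^{t_1}\max_{|x|\le R}B\,dt\le t_1+\epsilon R\qquad\text{for all }t_1\ge t_0,\ R>0 .
\end{equation}
We can choose a unit vector $\mathbf e$ and points $a<b$ such that $u=T\cdot\mathbf e$ satisfies
\[
u(a,t_0)=u_0,\qquad u(b,t_0)=u_0+9\zeta,\qquad\zeta\ge8\epsilon .
\]
Let $a_+$ be the first point after $a$ at which $u(\cdot,t_0)=u_0+5\zeta$. Let $a_-$ be the last point before $a_+$ at which $u(\cdot,t_0)=u_0+4\zeta$. Denote by $\xi(\alpha,t)$ the $V$-line through $(\alpha,t_0)$. As long as the lines $a_\pm$ exist,
\begin{equation}\label{between}
u_0+4\zeta-\epsilon\le u\le u_0+5\zeta+\epsilon\qquad\text{between them.}
\end{equation}
Since $\zeta>2\epsilon$, it suffices to confine these two lines to a cone.

Suppose that they exist up to time $t_1$. Put $R=Lt_1$, where $L$ is large and independent of $t_1$. The line $b$ can escape before $t_1$ only to $+\infty$; after such an escape put $\xi(b,t)=+\infty$. Let $I(t)$ be the image of $[\xi(a_-,t),\xi(b,t)]$ under the nearest point projection onto $[-R,R]$. For $u_0+6\zeta\le\mu\le u_0+8\zeta$ define
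\[
\omega_\mu(t)=\min_{x\in I(t)}\big(X(x,t)\cdot\mathbf e-\mu x\big).
\]
The function being minimized has $x$-derivative $u-\mu$, which is negative on the line $a_-$ and positive on the line $b$. So a minimum point is either interior to $I(t)$ or equal to $\pm R$, and locally in $t$ the minimum may be taken over a fixed compact subset of $[-R,R]$. Thus $\omega_\mu$ is Lipschitz, with $|\omega_\mu'|\le\max_{|x|\le R}B$. For large $L$ we have $I(t_0)=[a_-,b]$, and \eqref{Bint} gives $|\omega_\mu(t_1)|\le2\epsilon R$.

Let $x_*$ be a minimum point at time $t_1$ for $\mu=u_0+7\zeta$. Then $\omega_{\mu\pm\zeta}(t_1)\le\omega_\mu(t_1)\mp\zeta x_*$, and so $|x_*|\le4\epsilon R/\zeta\le R/2$. Hence $x_*$ is an interior minimum, and $u(x_*,t_1)=u_0+7\zeta$. By \eqref{between} it lies to the right of the line $a_+$. Therefore $\xi(a_+,t_1)\le Lt_1/2$.

The same argument between the lines $a$ and $a_+$, with $u_0+\zeta\le\mu\le u_0+3\zeta$, gives $\xi(a_-,t_1)\ge-Lt_1/2$. So neither of the lines $a_\pm$ escapes, and they bound a nontrivial band.
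\end{proof}

So far only $T$ is under control. To control the whole tangent plane, we use a second system of geodesic coordinates.

\begin{lemma}\label{lemsmall}
There is a number $L$ with the following property. For every $\delta>0$ there are a ray and a nontrivial band for it, contained in $|x|\le Lt$, on which $T$ and $E$ have oscillation at most $\delta$.
\end{lemma}

\begin{proof}
Let the band of Lemma \ref{lemband} lie in $|x|\le L_0t$. Fix $\Gamma'$ as in the second part of Lemma \ref{lemangle} for $L_0$, and put $L=2(L_0+1)$. We have $T'=T\cos\vartheta+E\sin\vartheta$, and $\vartheta\to\bar\vartheta\in(0,\pi/4)$ in the cone. So it suffices to find a nontrivial band for $\Gamma$ or for $\Gamma'$, inside the cone $|x|\le L_0t$, on which both $T$ and $T'$ have arbitrarily small oscillation.

Choose three adjacent nontrivial bands $\Sigma_-,\Sigma_0,\Sigma_+$ inside the given one, such that $T$ has small oscillation on their union $\Sigma$. The set $\mathcal L$ of limit values of $T'$ at infinity in $\Sigma_0$ is compact and connected. If it is a single point, then $\Sigma_0$ is the required band. Assume that it is not, so that it is infinite.

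Let $\mathcal Z$ be the set of unit vectors $\mathbf w$ such that $\mathbf w\cdot T_\infty(\alpha)=\cos\bar\vartheta$ for all labels $\alpha$ of $\Sigma_-$, or for all labels of $\Sigma_+$. On each of these bands $T_\infty$ takes two linearly independent values. Hence $\mathcal Z$ has at most four points.

Let $\mathbf w\in\mathcal L\setminus\mathcal Z$, and let $z_i\to\infty$ in $\Sigma_0$ with $T'(z_i)\to\mathbf w$. We claim that, for large $i$, the forward $V'$-line from $z_i$ stays in $\Sigma$. While it is in $\Sigma$, we have $t\ge t'(z_i)/(L_0+1)$ on it. So it can leave only after crossing all the $V$-lines of $\Sigma_-$, or all those of $\Sigma_+$. At the crossing with the line $\alpha$ we have $T'=\mathbf w+o(1)$, $T=T_\infty(\alpha)+o(1)$ and $T\cdot T'=\cos\bar\vartheta+o(1)$. If this happened for infinitely many $i$, then $\mathbf w$ would belong to $\mathcal Z$. This proves the claim. By Lemma \ref{lemangle}, a $V'$-line that stays in $\Sigma$ exists for all later $t'$ and satisfies $|x'|\le Lt'$.

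Using two different vectors $\mathbf w$, we obtain two $V'$-lines in $\Sigma$ along which $T'$ has different limits. They bound a nontrivial band $\Sigma'$ for $\Gamma'$. The set $\Sigma'\setminus\Sigma$ is bounded. To see this, remove from $\M$ the band $\Sigma$ and a large coordinate rectangle containing the initial segments of both bands. What remains is connected, misses $\partial\Sigma'$, and contains points with $t'<0$. It is therefore disjoint from $\Sigma'$.

Thus $T$ has small oscillation on $\Sigma'$, once we increase its initial time. Finally we pass to a nontrivial band inside $\Sigma'$ on which $T'$ has small oscillation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Take the band $\Sigma$ of Lemma \ref{lemsmall}, with $\delta$ small in terms of $L$. The constants in $O(\delta)$ below depend only on $L$. By shrinking $\Sigma$, we may assume that the values $T_\pm$ of $T_\infty$ on its two sides $x=\xi_\pm(t)$ satisfy
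\[
\psi:=|T_+-T_-|=\max_{\alpha,\beta}|T_\infty(\alpha)-T_\infty(\beta)|\in(0,\delta].
\]

{\bf Step 1.} \emph{Choice of axes in $\R^3$.} We have $V(X-xT)=BE-x\,VT$. By \eqref{B} and \eqref{V}, it follows that
\begin{equation}\label{position}
X=xT_\infty(\alpha)+t\bar E+O(1)\quad\text{on }\Sigma,\qquad\bar E=\frac1t\int_{t_0}^tE\,dt,
\end{equation}
where the integral is taken along the $V$-line $\alpha$. Since $E\cdot T=0$, we have $\bar E\cdot T_\infty(\alpha)\to0$.

Let $X_\pm$ and $\bar E_\pm$ be the values on the two sides at time $t$. Insert \eqref{position} into $X_+-X_-=\int_{\xi_-}^{\xi_+}T\,dx$, and take the inner product with $T_-$. This gives
\[
t\,\bar E_+\cdot T_-=\int_{\xi_-}^{\xi_+}(T\cdot T_--1)\,dx+\xi_+(1-T_+\cdot T_-)+o(t).
\]
Hence $|\bar E_+\cdot T_-|\le2L\psi^2+o(1)$. So the unit vector $\mathbf n=(T_+-T_-)/\psi$ satisfies $|\bar E_+\cdot\mathbf n|\le2L\psi+o(1)$, and therefore $E\cdot\mathbf n=O(\delta)$ on $\Sigma$.

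We take the first axis of $\R^3$ along $T_++T_-$, and the third along $\pm\mathbf n$. For the appropriate sign, the frame $(T,E,N)$ is within $O(\delta)$ of the standard basis on $\Sigma$. By \eqref{position},
\begin{equation}\label{position2}
X=(x,t,0)+O(\delta t)\qquad\text{on }\Sigma\text{ for large }t .
\end{equation}

\medskip
{\bf Step 2.} \emph{A strip that is a graph.} Near each point of $\Sigma$ the surface is a graph $X_3=f(X_1,X_2)$, with
\[
p=f_1=-N_1/N_3,\qquad\lambda=f_{12}^2-f_{11}f_{22}=k^2(1+|\nabla f|^2)^2 .
\]
By the choice of axes, $T_\pm$ is proportional to $(1,0,\pm p_*)$ for some $p_*\ne0$. Since $N\cdot T=0$, we see that $p\to\pm p_*$ along the two sides of $\Sigma$.

By \eqref{position2}, the function $y=X_2$ is proper on $\Sigma$. For large $y_0$, the regular level set $\{y=y_0\}$ separates the initial segment of $\Sigma$ from infinity. It therefore contains an arc joining the two sides. Choose a subarc along which $p$ goes from $-p_*/2$ to $p_*/2$ and $|p|\le|p_*|/2$.

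Where $f_{11}=0$ we have $|f_{12}|=\sqrt\lambda$. So the argument leading to \eqref{V} gives a $C^1$ vector field $W=\partial/\partial X_2+v\,\partial/\partial X_1$ near $\Sigma$ with
\[
|Wp|\le2\sqrt\lambda\le Ck\le Ce^{-y}.
\]
For large $y_0$, the $W$-lines issuing from the subarc keep $|p|<3|p_*|/4$. They cannot reach the sides of $\Sigma$, and so they exist for all $y\ge y_0$. Their projections to the $(X_1,X_2)$-plane are curves $X_1=\xi(\alpha,y)$, with $\xi_\alpha>0$ for a suitable parametrization of the subarc. These curves fill a strip $\Omega$. The flow defines a $C^1$ map from $\Omega$ to $\Sigma$ which is a right inverse of the projection, and hence an embedding. On $\Omega$ the function $f=X_3$ satisfies (H2), and $P(0)\ne P(1)$.

\medskip
{\bf Step 3.} \emph{Narrowing the strip.} Divide $[0,1]$ into a large number of consecutive intervals, such that $P$ takes different values at the two ends of each. For large $y$ the $i$-th interval has a center curve $\gamma_i$. Since $\lambda$ is integrable on $\Omega$, \eqref{center} shows that $\gamma_i(y)/y$ has a limit $\mu_i$. These limits are nondecreasing in $i$, and $|\mu_i|\le L+1$ by \eqref{position2}. If there are enough intervals, then $\mu_{i+1}-\mu_{i-1}\le\delta$ for some $i$. We keep only the $i$-th interval, relabel it as $[0,1]$, put $\mu=\mu_i$, and increase $y_0$. Then $|X_1-\mu y|\le2\delta y$ on the new strip.

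By \eqref{polar}, the Hessian of $\rho^2/2$ is $\g+O(1/\rho)$. On $\Gamma$ we have $\rho\nabla\rho=te_2$. Integrating along the geodesics $t=\text{const}$, we get $\rho\nabla\rho=xe_1+te_2+O(1)$ in the cone $|x|\le Lt$. With \eqref{position2}, this gives
\[
\nabla\rho=\frac{\mu e_1+e_2}{\sqrt{1+\mu^2}}+O(\delta)\qquad\text{on the strip.}
\]
Now use $X_1-\mu y$ and $y$ as the coordinates of the strip. This shear changes neither $p$ nor $\lambda$. The new coordinate vector fields are $e_1+O(\delta)$ and $\mu e_1+e_2+O(\delta)$, and $\rho\ge t\ge y/2$. So (H1) holds if $\delta$ is small. Since (H2) holds and $P(0)\ne P(1)$, this contradicts Theorem \ref{thmstrip}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\eps\le e^{-4\rho}$. Let $k_*$ be as in Theorem \ref{general}. By Whitney's approximation theorem \cite{Wh}, a continuous function on $\R^2$ can be approximated uniformly by real analytic functions. Applying this to $\ln k_*$, we find a real analytic function $k>0$ with $k_*^2/2\le k^2\le2k_*^2\le\eps$.

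For $z\in\R^2$, let $\phi(z,s)$ solve
\[
\phi_{ss}=|z|^2k^2(sz)\,\phi,\qquad\phi(z,0)=0,\quad\phi_s(z,0)=1 .
\]
Then $\phi$ is real analytic, and $\phi(z,1)=1+|z|^2\int_0^1(1-s)k^2(sz)\phi(z,s)\,ds$. Hence
\[
\g=|dz|^2+\frac{\phi(z,1)^2-1}{|z|^2}\,(z_1dz_2-z_2dz_1)^2
\]
is a real analytic metric. It is complete, since $\g\ge|dz|^2$. In polar coordinates $\g=d\rho^2+G^2d\theta^2$, where $G=\rho\,\phi(z,1)$ satisfies $G_{\rho\rho}=k^2G$. So $z$ is a system of normal coordinates, $K=-k^2$, and (A1) holds. Finally, $G\le\rho G_\rho$ gives $\ln G_\rho\le\int_0^\infty\rho\,\eps\,d\rho\le1/16$. Therefore
\[
0<\int_\M|K|\,dA=\int_0^{2\pi}\big(G_\rho(\theta,\infty)-1\big)\,d\theta\le2\pi(e^{1/16}-1)<2\pi .
\]
Thus (A2) holds as well, and Theorem \ref{general} applies.
\end{proof}

\end{document}
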